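# Prasad's conjecture for regular supercuspidal L-packets, and the Lapid–Prasad conjecture for supercuspidal L-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Prasad's multiplicity formula for Galois pairs $H(E)/H(F)$ for all of Kaletha's regular supercuspidal L-packets and all quadratic extensions $E/F$. For general groups this was known only when $E/F$ is unramified. We also prove the distinction criterion for non-regular supercuspidal packets, and the Lapid–Prasad conjecture for all of Kaletha's supercuspidal packets and all involutions.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$. We impose the usual hypotheses of Kaletha's construction on each connected reductive group $G$: it splits over a tame extension, and $p$ is odd, is not bad for $G$, and does not divide $|\pi_1(G_{\rm der})|\cdot|\pi_0(Z(G))|$. For a tame group it suffices that $p$ be odd and prime to the order of the Weyl group.

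### 1.1. The problems

Let $E/F$ be a quadratic extension with character $\omega:\Gamma_F\to\{\pm1\}$, and let $H$ be quasi-split over $F$. Each $\beta\in B:=H^1(\mathrm{Gal}(E/F),H(E))$ defines a pure inner form $H_\beta$ with $H_\beta(E)=H(E)$. Prasad [Pr] introduced two objects:

- the quadratic character $\omega_H$ of $H_\beta(F)$ whose parameter in $H^1(W_F,Z(\hat H))$ is $w\mapsto\prod_{\alpha>0}\alpha(\omega(w))$, where roots of $H$ are viewed as cocharacters of the dual torus;
- the L-group ${}^LH^{\rm op}=\hat H\rtimes W_F$, in which the usual action of each $w\notin W_E$ is composed with the pinned Chevalley involution.

Let $\pi$ be a discrete series representation of $H(E)$ with enhanced parameter $(\varphi,\lambda)$. Prasad's conjecture ([Pr]; see also [Wa, §1] and [BP2, Conjecture 3.16]) predicts
$$\sum_{\beta\in B}\dim\mathrm{Hom}_{H_\beta(F)}(\pi,\omega_H)=\sum_{\tilde\varphi}\dim\lambda^{S_{\tilde\varphi}}.\tag{P}$$
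Here $\tilde\varphi$ runs over the conjugacy classes of extensions of $\varphi$ to parameters of $H^{\rm op}$ over $F$, and $S_{\tilde\varphi}\subset S_\varphi$ are the centralizers in $\hat H$.

The Lapid–Prasad conjecture concerns an arbitrary involution $\theta$ of a group $G$. It predicts that an L-packet with a $G^\theta(F)$-distinguished member is stable under $\pi\mapsto\pi^\vee\circ\theta$.

### 1.2. Previous results

Prasad's conjecture is known for several particular groups; see the survey in [Wa, §1]. For general groups, Beuzart-Plessis [BP1] treated the Steinberg representation, and Zhang [Z1] obtained necessary conditions for regular depth-zero packets.

The strongest supercuspidal result we know is Wang's [Wa]. He proves (P) for regular supercuspidal packets when $E/F$ is **unramified**. For ramified $E/F$ he treats $\mathrm{SL}_2$, $\mathrm{GL}_2$, and $\mathrm{GL}_n$ and $\mathrm U_n$ with $n$ odd. He reduces the general case to a conjectural identity between quadratic characters.

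Zhang [Z2] proved the Lapid–Prasad conjecture for regular **depth-zero or epipelagic** supercuspidals. He also treated regular supercuspidals for unramified Galois involutions. He identified the obstacle in general as the unproved triviality of the Hakim–Murnaghan character on norms. Dagan [Da] has recently proved a finite-field analogue.

### 1.3. New results

By a *supercuspidal parameter* we mean a torally wild supercuspidal parameter in the sense of [K2]. If $p$ is prime to the order of the Weyl group, these are all the discrete parameters that are trivial on $\mathrm{SL}_2$.

Such a parameter $\varphi:W_E\to{}^LH$ determines an $E$-torus $S$ and a finite-index subgroup $A=\hat S^{\Gamma_E}$ of $S_\varphi$. Its packet consists of the irreducible constituents of representations $\pi_j$, indexed by the admissible embeddings $j:S\to H_E$. Each $j$ gives a character $\lambda_j$ of $\pi_0(A)$; see §2. If $\varphi$ is regular, then $A=S_\varphi$, and $\pi_j$ is irreducible with enhanced parameter $(\varphi,\lambda_j)$.

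Let $\mathcal E$ be the set of L-homomorphisms $\tilde\varphi:W_F\to{}^LH^{\rm op}$ whose restriction to $W_E$ equals $\varphi$. The group $S_\varphi$ acts on $\mathcal E$ by conjugation. An element $z\in Z(\hat H)^{\Gamma_F}$ acts by multiplying $\tilde\varphi(w)$ by $z$ for $w\notin W_E$. We view $\beta\in B$ as a character of $Z(\hat H)^{\Gamma_F}$ by Kottwitz's isomorphism.

**Theorem A.** *For every quadratic extension $E/F$, every supercuspidal parameter $\varphi$, and all $j$ and $\beta$,*
$$\dim\mathrm{Hom}_{H_\beta(F)}(\pi_j,\omega_H)=\dim\{f:\mathcal E\to\mathbb C\mid f(sz\cdot\tilde\varphi)=\lambda_j(s)\beta(z)f(\tilde\varphi)\ \ \forall s\in A,\ z\in Z(\hat H)^{\Gamma_F}\}.$$

**Corollary B.**

1. *Formula (P) holds for every member of every regular supercuspidal packet.*
2. *For every supercuspidal $\varphi$, formula (P) holds with $\pi=\pi_j$ and $\lambda=\mathrm{Ind}_A^{S_\varphi}\lambda_j$.*
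3. *A supercuspidal packet has an $(H_\beta(F),\omega_H)$-distinguished member for some $\beta$ if and only if its parameter extends to $H^{\rm op}$. In that case $\beta=1$ works.*

**Theorem C.** *Let $\theta$ be any $F$-involution of $G$.*

1. *Every $G^\theta(F)$-distinguished regular supercuspidal representation $\pi$ satisfies $\pi^\vee\cong\pi\circ\theta$.*
2. *The Lapid–Prasad conjecture holds for the packet of every supercuspidal parameter, regular or not.*

Throughout, packets are Kaletha's, with the base point specified in §2.4. When $\pi_j$ is reducible, we do not separate its constituents in Theorem A; their labelling in [K2] depends on choices.

The key idea comes from Oi and Tokimoto [OT]. They compare two sets of $\chi$-data one Galois orbit of roots at a time, and match the discrepancy with a sign character from Yu's construction. We apply this idea to Kaletha's $\chi$-data over $E$ and $\chi$-data for a torus of $H^{\rm op}$ over $F$ (§6). The strategy of reducing (P) to tori is Wang's.

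## 2. Recollections

### 2.1. Roots

Extend the valuation $\mathrm{val}$ of $F$ to $\bar F$. Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p_F$ but not on $\mathcal O_F$, and put $\psi_L=\psi\circ\mathrm{Tr}_{L/F}$. We write $k_L$ for residue fields, $k=k_F$, and $\mathrm{sgn}_C$ for the character of order two of a cyclic group $C$ of even order.

Let $S\subset G$ be a tame elliptic maximal torus, $R$ its root system, and $x$ its point in the reduced building. Let $F_\alpha$ and $F_{\pm\alpha}$ be the fields of definition of $\alpha$ and $\{\pm\alpha\}$. The root $\alpha$ is *symmetric* if these fields differ. It is then *ramified* or *unramified* according to the extension $F_\alpha/F_{\pm\alpha}$. For $t\in S(F)$ the element $\alpha(t)$ is a unit, with reduction $\bar\alpha(t)$.

Let $\mathrm{ord}_F(\alpha)$ be the set of jumps of the Moy–Prasad filtration of $\mathfrak g_\alpha(F_\alpha)$ at $x$. It is a coset of $\mathrm{val}(F_\alpha^\times)$, and
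$$\mathrm{ord}_F(-\alpha)=-\mathrm{ord}_F(\alpha),\qquad \mathrm{ord}_E(\alpha)=\mathrm{ord}_F(\alpha)+\mathrm{val}(E_\alpha^\times).$$
Suppose that $\alpha$ is symmetric. Let $\tau$ generate $\mathrm{Gal}(F_\alpha/F_{\pm\alpha})$ and let $0\ne X\in\mathfrak g_\alpha(F_\alpha)$. Then $c_\alpha=[X,\tau X]/d\alpha^\vee(1)$ lies in $F_{\pm\alpha}^\times$, and its valuation is twice the depth of $X$. Hence
$$\mathrm{ord}_F(\alpha)\subset\tfrac12\mathrm{val}(F_{\pm\alpha}^\times).\tag{2.1}$$
The *toral invariant* of $\alpha$ is $\omega_{F_\alpha/F_{\pm\alpha}}(c_\alpha)$.

### 2.2. Representations

A character $\mu$ of $S(F)$ has a Howe factorization $\mu=\mu_{-1}\prod_{i=0}^d\xi_i$ [K1, §3.6]. Here $S\subset G^0\subset\dots\subset G^d=G$ is a twisted Levi sequence, $\mu_{-1}$ has depth zero, and $\xi_i$ is a character of $G^i(F)$. Put $R^0=R(S,G^0)$ and $\xi=\prod_i\xi_i|_{G^0(F)}$. If $\alpha$ is a root of $G^{i+1}$ but not of $G^i$, let $r_\alpha>0$ be the depth of $\xi_i$.

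Put $K^0=G^0(F)_x$, $K^0_+=G^0(F)_{x,0+}$ and $\mathcal K=K^0/K^0_+$. Let $\mathcal S$ be the image of $S(F)$ in $\mathcal K$, and let $\mathsf G$ be the connected reductive quotient of $G^0$ at $x$.

Call $(S,\mu)$ *non-singular* if $S$ is maximally unramified in $G^0$, so that it reduces to an elliptic maximal torus $\mathsf S\subset\mathsf G$, and $\mu_{-1}|_{\mathsf S(k)}$ is non-singular in the sense of Deligne–Lusztig. Regular pairs are non-singular.

For such a pair, Kaletha extends the cuspidal representation $\pm R_{\mathsf S}^{\mathsf G}(\mu_{-1})$ to the normal subgroup $\mathcal S\,\mathsf G(k)$ of $\mathcal K$. Let $\rho$ be the induction of this extension to $\mathcal K$. Applying the untwisted Yu construction to each irreducible summand in $\Psi=(\vec G,x,\rho,\vec\xi)$ gives
$$\pi_{(S,\mu)}=\text{c-Ind}_K^{G(F)}\kappa.$$

Each element of $\mathcal S\,\mathsf G(k)$ is uniquely a commuting product $sv$, where $v\in\mathsf G(k)$ is unipotent and $s$ has semisimple image in $\mathsf G_{\rm ad}$. Write $\mathsf G_s$ for the connected centralizer, $Q$ for Green functions, and $\sigma(\mathsf M)=(-1)^{\mathrm{rank}_k\mathsf M}$. The character of $\rho$ vanishes outside $\mathcal S\,\mathsf G(k)$. The Deligne–Lusztig character formula ([K1, §3.4], [K2, §2]) gives
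$$\mathrm{tr}\,\rho(sv)=\sigma(\mathsf G)\sigma(\mathsf S)\frac{|\mathsf S(k)|}{|\mathsf G_s(k)|}\sum_{h\in\mathcal K/\mathcal S,\ s\in{}^h\mathcal S}{}^h\mu_{-1}(s)\,Q^{\mathsf G_s}_{{}^h\mathsf S}(v).\tag{2.2}$$

### 2.3. Packets

For $\alpha\notin R^0$, define $a_\alpha\in F_\alpha^\times$ modulo $1+\mathfrak p_{F_\alpha}$ by
$$\mu\big(N_{F_\alpha/F}\,\alpha^\vee(1+X)\big)=\psi_{F_\alpha}(a_\alpha X)\qquad(X\in F_\alpha,\ \mathrm{val}\,X\ge r_\alpha).\tag{2.3}$$
Thus $\mathrm{val}\,a_\alpha=-r_\alpha$. Kaletha's tame $\chi$-data $\chi=(\chi_\alpha)$ and the characters $\epsilon_\alpha$ of $S(F)$ are as follows.

| Type of $\alpha$ | $\chi_\alpha$ | $\epsilon_\alpha(t)$ for $\alpha\notin R^0$ |
|---|---|---|
| asymmetric | trivial | $\mathrm{sgn}_{k_{F_\alpha}^\times}\bar\alpha(t)$ if $r_\alpha/2\in\mathrm{ord}_F(\alpha)$ |
| symmetric unramified | unramified quadratic | $\mathrm{sgn}_{k_{F_\alpha}^1}\bar\alpha(t)$ if $r_\alpha/2\in\mathrm{ord}_F(\alpha)$ |
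| symmetric ramified | $\chi_\alpha(2a_\alpha)=\varepsilon(\frac12,\omega_{F_\alpha/F_{\pm\alpha}},\psi_{F_{\pm\alpha}})$ | the toral invariant if $\bar\alpha(t)=-1$ |

Here $k^1_{F_\alpha}$ is the norm-one subgroup. In all remaining cases $\epsilon_\alpha(t)=1$. Let $\epsilon$ be the product of the $\epsilon_\alpha$ over the $\Gamma_F\times\{\pm1\}$-orbits in $R$.

Let $\varphi$ be a supercuspidal parameter, and let $P_F\subset I_F$ be the wild inertia and inertia groups. We use the following facts from [K1, §§5.2–5.3] and [K2, §4].

- The group $\hat M=Z_{\hat G}(\varphi(P_F))^\circ$ is reductive, $C=Z_{\hat G}(\varphi(I_F))^\circ$ is a torus, and $\hat S=Z_{\hat M}(C)$ is a maximal torus of $\hat G$.
- The action of $\varphi$ on $\hat S$ defines an $F$-torus $S$. We have $\varphi={}^Lj_\chi\circ\varphi_\mu$ for a character $\mu$ of $S(F)$, where ${}^Lj_\chi$ is the Langlands–Shelstad embedding for the above $\chi$-data. The coroots of $\hat M$ form $R^0$.
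- The packet on $G(F)$ consists of the constituents of $\pi_j=\pi_{(jS,\,\epsilon\cdot(\mu\circ j^{-1}))}$, where $j$ runs over the stable class of admissible embeddings. These pairs are non-singular.

This is the presentation used in [OT, §4]. The papers [K2] and [FKS, §4.4] use other $\chi$-data together with the twisted Yu construction. Each of these two changes amounts to a twist by the same quadratic character $\epsilon_\flat$, so they cancel [FKS, Theorem 3.4 and §4.2].

We need two properties of L-embeddings.

**(L1)** [LS, §§2.6, 3.3] Let $\chi,\chi^*$ be two sets of $\chi$-data, and put $\zeta_\alpha=\chi_\alpha/\chi^*_\alpha$. Then ${}^Lj_\chi\circ\varphi_\mu$ is $\hat S$-conjugate to ${}^Lj_{\chi^*}\circ\varphi_{\mu\zeta}$. The character $\zeta$ is a product over the $\Gamma_F\times\{\pm1\}$-orbits. Its factor at $t$ is $\zeta_\alpha(\alpha(t))$ for asymmetric $\alpha$. For symmetric $\alpha$ it is $\zeta_\alpha(\delta)$, where $\delta\in F_\alpha^\times$ satisfies $\delta/\tau\delta=\alpha(t)$.

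**(L2)** [Sch, §4] For any $\chi$-data $\chi^*$, the restriction of ${}^Lj_{\chi^*}$ to $\hat S\rtimes W_E$ is, up to $\hat S$-conjugacy, the embedding for the $\chi$-data $\chi^*_\alpha\circ N_{E_\alpha/F_\alpha}$.

### 2.4. The base point

For Theorem A we apply §2.3 to $H_E$ over $E$. Fix an $F$-pinning of $H$ and an element $\iota\in E^\times$ of trace zero. Together with $\psi_E(\iota\,\cdot)$, the pinning defines a Whittaker datum $\mathfrak w$. Its character is trivial on the $F$-points of the unipotent radical, as Prasad requires.

Choose $a$-data $(a_\alpha)$ for $S$ that satisfy (2.3) over $E$ for $\alpha\notin R^0$ and are units for $\alpha\in R^0$. The $a$-data $(a_\alpha/\iota)$ and the pinning define a Galois cocycle $m$ in the normalizer of the pinned torus of $H_{\rm sc}$ [LS, §2.3]. By Kneser's theorem, $m(\gamma)=h^{-1}\gamma(h)$ for some $h$. Then $\mathrm{Ad}(h)$ gives an admissible embedding $j_{\mathfrak w}:S\to H_E$ with trivial splitting invariant.

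The $H(E)$-class of $j_{\mathfrak w}$ does not depend on the choice of $a$-data, because two choices differ by norms at the symmetric roots [LS, §2.3]. Put
$$\lambda_j=\mathrm{inv}(j_{\mathfrak w},j)\in H^1(E,S)=\pi_0(A)^*.$$
This is the base point that [K1, Lemma 6.2.2] identifies with the $\mathfrak w$-generic member of a toral packet; see [FKS, §4.4] for general packets and large $p$. We use only its definition, not its genericity. Corollary B(3) and Theorem C do not involve a base point.

## 3. A multiplicity formula

Let $\theta$ be an involution of $G$. Call a non-singular pair $(S,\mu)$ *adapted* if $\theta S=S$ and $\mu$ is trivial on $S(F)_{0+}^\theta$. Since $p$ is odd, the second condition means that $\mu\circ\theta=\mu^{-1}$ on $S(F)_{0+}$. Then $\theta$ fixes $x$ and preserves every $G^i$.

Let
$$V=\bigoplus_{\alpha\in\Gamma_F\backslash(R\smallsetminus R^0)}\mathfrak g_\alpha(F_\alpha)_{x,r_\alpha/2}\big/\mathfrak g_\alpha(F_\alpha)_{x,(r_\alpha/2)+}.$$
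This is the sum of Yu's symplectic $\mathbb F_p$-spaces, and $K^0$ acts on it. The Hakim–Murnaghan character of $K^{0,\theta}$ is
$$\eta(g)=\mathrm{sgn}_{\mathbb F_p^\times}\det(g\mid V^\theta).$$

Consider the $\Gamma_F$-orbits of symmetric roots $\alpha\in R^0$ with $0\in\mathrm{ord}_F(\alpha)$. Call such an orbit *real* if $\theta\alpha\in-I_F\alpha$, and *imaginary* if $\theta\alpha\in I_F\alpha$. For $t\in S^\theta(F)$ put
$$\nu(t)=\prod_{\text{real orbits}}\bar\alpha(t)\in\{\pm1\},\qquad e=(-1)^{\#\text{imaginary orbits}}.$$

**Proposition 3.1.** *For every non-singular pair $(S,\mu)$,*
$$\dim\mathrm{Hom}_{G^\theta(F)}(\pi_{(S,\mu)},1)=\sum_g e({}^gS,{}^g\mu).$$
*The sum is over those $g\in G^\theta(F)\backslash G(F)/S(F)$ for which $({}^gS,{}^g\mu)$ is adapted and ${}^g\mu=\eta\nu$ on $({}^gS)^\theta(F)$.*

For regular pairs, compare [Z2] and [Wa, §6]. The sum is finite because there are finitely many $G^\theta(F)$-classes of $\theta$-stable maximal tori.

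*Proof.* **Step 1: reduction to $K^0$.** Say that $\theta$ is *compatible* with $\Psi$ if $\theta K^0=K^0$ and $\xi$ is trivial on $K_+^{0,\theta}$. Equivalently [HL, §1.1], some refactorization of $\Psi$ is $\theta$-symmetric: $\theta$ fixes $x$, preserves each $G^i$, and inverts each $\xi_i$.

We use the following results of [HM, Propositions 5.7 and 5.20, Theorem 5.26]; see also [HL, §§2–3] and [Ha, §3]. Their Hypothesis C holds by [K1, Lemma 3.5.2].

- If $\mathrm{Hom}_{K^\theta}(\kappa,1)\neq0$, then some $K$-conjugate of $\theta$ is compatible with $\Psi$.
- If $\theta$ is compatible with $\Psi$, then $\mathrm{Hom}_{K^\theta}(\kappa,1)\cong\mathrm{Hom}_{K^{0,\theta}}(\rho\otimes\xi,\eta)$.

Compatibility does not involve $\rho$, so both statements hold for reducible $\rho$.

Suppose that $\theta$ and its conjugate by $y\in K$ are both compatible. We claim that $y\in K^0K^\theta$. We may assume $y\in K\cap G(F)_{x,0+}$. Then $y\theta(y)^{-1}$ normalizes $G^0$, so it lies in $K^0_+$ [HL, Lemma 3.6]. Since $K^0_+$ is pro-$p$, this element equals $h\theta(h)^{-1}$ with $h\in K^0_+$. Thus $h^{-1}y\in K^\theta$, proving the claim.

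Mackey's formula now gives
$$\dim\mathrm{Hom}_{G^\theta(F)}(\pi_{(S,\mu)},1)=\sum_g\dim\mathrm{Hom}_{({}^gK^0)^\theta}({}^g(\rho\otimes\xi),\eta),$$
summed over the $g\in G^\theta(F)\backslash G(F)/K^0$ for which $\theta$ is compatible with ${}^g\Psi$.

If $\theta S=S$, then $(S,\mu)$ is adapted exactly when $\theta$ is compatible with $\Psi$. One direction holds because $\mu=\xi$ on $S(F)_{0+}$. Conversely, for an adapted pair, the character $\xi\cdot(\xi\circ\theta)$ is trivial on $S(F)_{0+}$. It is therefore trivial on $K^0_+$ [HM, Lemma 2.52]. So $\xi^2$, and hence $\xi$, is trivial on the pro-$p$ group $K^{0,\theta}_+$.

It remains to prove the following for compatible $\theta$. The number $n=\dim\mathrm{Hom}_{K^{0,\theta}}(\rho\otimes\xi,\eta)$ equals the sum in the proposition taken over $K^{0,\theta}\backslash K^0/S(F)$.

**Step 2: averaging the character.** Pass to a $\theta$-symmetric refactorization. This twists $\mu_{-1}$ and $\rho$ by a depth-zero character of $G^0(F)$. Such a character kills the unipotent elements of $\mathsf G(k)$, since these lift to unipotent elements. So (2.2) remains valid.

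Now $\eta'=\eta\xi^{-1}$ is a quadratic character of $K^{0,\theta}$. It factors through $\mathcal K^\theta=K^{0,\theta}/K_+^{0,\theta}$ and kills unipotent elements.

Let $Z$ be the $\theta$-fixed part of the image of $Z(G^0)(F)$ in $\mathcal K$. It is central and of finite index in $\mathcal K^\theta$, and $\nu$ is trivial on it. If $\mu_{-1}\ne\eta'$ on $Z$, both sides vanish. Otherwise $n$ is the average of $\eta'\,\mathrm{tr}\rho$ over $\mathcal K^\theta/Z$. By uniqueness, an element $sv$ is $\theta$-fixed exactly when $s$ and $v$ are.

Let $\mathsf M$ be a connected reductive $k$-group with an automorphism $\theta$ satisfying $\theta^2=1$, and let $\mathsf T$ be a maximal torus. Lusztig [Lu, Theorems 3.3 and 3.4] proves
$$|\mathsf T(k)|\sum_{v\in\mathsf M^\theta(k)\text{ unipotent}}Q^{\mathsf M}_{\mathsf T}(v)=\sigma(\mathsf T)\sum_{y\in\mathsf M(k),\ \theta({}^y\mathsf T)={}^y\mathsf T}\sigma\big(Z_{\mathsf M}(({}^y\mathsf T)^{\theta,\circ})\big).$$
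Insert this into (2.2) with $\mathsf M=\mathsf G_s$, and replace $yh$ by $h$. The sum over $y$ cancels the factor $|\mathsf G_s(k)|^{-1}$, and we obtain
$$n=\frac1{[\mathcal K^\theta:Z]}\sum_{\substack{h\in\mathcal K/\mathcal S\\ \theta({}^h\mathsf S)={}^h\mathsf S}}\ \sum_{s\in({}^h\mathcal S\cap\mathcal K^\theta)/Z}\eta'(s)\,{}^h\mu_{-1}(s)\,\sigma(\mathsf G)\,\sigma\big(Z_{\mathsf G_s}(({}^h\mathsf S)^{\theta,\circ})\big).\tag{3.1}$$

**Step 3: lifting tori.** Suppose that ${}^h\mathsf S$ is $\theta$-stable. Maximally unramified tori at $x$ with the same reduction are $K^0_+$-conjugate ([De, Lemma 2.2.2], [K1, §3.4]). So $\theta$ acts on the set of $K^0_+$-conjugates of ${}^hS$, which is $K^0_+/{}^hS(F)_{0+}$.

Because $K^0_+$ is pro-$p$ and $p$ is odd, $\theta$ has fixed points on this set, and they form one $K_+^{0,\theta}$-orbit (Glauberman's lemma). Hence the $\mathcal K^\theta$-orbits of the cosets $h$ in (3.1) correspond to the $h\in K^{0,\theta}\backslash K^0/S(F)$ with ${}^hS$ $\theta$-stable. The stabilizer ${}^h\mathcal S\cap\mathcal K^\theta$ is the image of $({}^hS)^\theta(F)$.

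**Step 4: signs.** Take $h=1$ to simplify notation. The roots of $\mathsf S$ in $\mathsf G$ correspond to the $I_F$-orbits of roots $\alpha\in R^0$ with $0\in\mathrm{ord}_F(\alpha)$. The element $s$ acts on the corresponding root line by $\bar\alpha(s)$.

For a connected reductive group $\mathsf M$ with maximal torus $\mathsf S$, the sign $\sigma(\mathsf M)\sigma(\mathsf S)$ is $-1$ raised to the number of symmetric Frobenius orbits of roots. The roots of $Z_{\mathsf G_s}(\mathsf S^{\theta,\circ})$ are those negated by $\theta$ and trivial on $s$.

If $\theta$ preserves a symmetric Frobenius orbit, it acts on it by $\pm1$, since it commutes with the transitive cyclic action of Frobenius. So the symmetric orbits that are neither real nor imaginary occur in pairs. Therefore
$$\sigma(\mathsf G)\,\sigma\big(Z_{\mathsf G_s}(\mathsf S^{\theta,\circ})\big)=e\,\nu(s).$$
By orthogonality of characters, each $\mathcal K^\theta$-orbit in (3.1) contributes $e$ if ${}^h\mu_{-1}=\eta'\nu$ on its stabilizer, and $0$ otherwise. This condition says ${}^h\mu=\eta\nu$. ∎

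**Remark 3.2.** Let $G=\mathrm{Res}_{E/F}H_E$ and $G^\theta=H_\beta$. Then Proposition 3.1 also holds with $1$ replaced by $\omega_H$ and $\eta\nu$ replaced by $\omega_H\eta\nu$.

To see this, pull the Yu datum back to a tame $z$-extension $\tilde H\to H_\beta$ [K1, §§3.5, 3.7.4]. This map is surjective on $F$-points and $E$-points, also for maximal tori, so neither side changes. The proof above applies, because $\tilde H_{\rm der}$ is simply connected and so Hypothesis C holds.

Now $\omega_H$ comes from a quadratic character of $D(F)$, where $D=\tilde H/\tilde H_{\rm der}$. Extend it to a depth-zero character $\tilde\omega$ of $D(E)$. Apply the proposition to $\pi_{(S,\mu)}\otimes\tilde\omega^{-1}=\pi_{(S,\mu\tilde\omega^{-1})}$.

## 4. Proof of Theorem C

The following lemma removes the obstacle identified in [Z2].

**Lemma 4.1.** *If $(S,\mu)$ is adapted and $s\in S(F)$, then $\eta(s\theta(s))=\nu(s\theta(s))=1$.*

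*Proof.* Put $t=s\theta(s)$. For a real orbit we have $\bar\alpha(\theta s)=\bar\alpha(s)^{-1}$, so $\nu(t)=1$.

For $\eta$, use a $\theta$-symmetric refactorization. The symplectic form on $V$ is obtained by evaluating Yu's extensions of the $\xi_i$ on commutators. It is therefore preserved by $S(F)$ and negated by $\theta$. So the eigenspaces $V^\theta$ and $V^{-\theta}$ are complementary Lagrangians.

Let $\mathcal A\subset\mathrm{End}(V)$ be the $\mathbb F_p$-algebra generated by $S(F)$. This group acts through a finite abelian group of order prime to $p$, so $\mathcal A$ is a product of fields. Conjugation by $\theta$ and the adjoint $*$ are commuting automorphisms of $\mathcal A$ of order at most two, and $s^*=s^{-1}$.

Let $\Delta\subset\mathrm{Aut}(\mathcal A)$ be the group they generate. The $\Delta$-invariant idempotents decompose $V$ orthogonally into $\theta$-stable pieces. We may thus assume that $\Delta$ is transitive on the field factors of $\mathcal A$. There are three cases.

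- If $\theta=1$ on $\mathcal A$, then $s$ preserves $V^\theta$ and $t$ acts as $s^2$.
- If $\theta=*$ on $\mathcal A$, then $t$ acts trivially.
- Otherwise there is a unit $c\in\mathcal A$ with $\theta(c)=-c$ and $c^*=c$. Indeed, nonzero $\Delta$-eigenvectors are units, by transitivity. So the characters of $\Delta$ occurring in $\mathcal A$ form a group. This group separates the points of $\Delta$, so every character occurs. Now $c$ maps $V^\theta$ onto $V^{-\theta}$, and $(v,w)\mapsto\langle v,cw\rangle$ is a nondegenerate alternating form on $V^\theta$. It is preserved by $t$, so $\det(t\mid V^\theta)=1$.

In every case the determinant is a square. ∎

*Proof of Theorem C.* Suppose that a constituent of $\pi_{(S,\mu)}$ is distinguished. Then the sum in Proposition 3.1 is nonempty. After conjugation, $(S,\mu)$ is adapted and $\mu=\eta\nu$ on $S^\theta(F)$. Lemma 4.1 gives $\mu\circ\theta=\mu^{-1}$.

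By [HM, Theorem 4.25] and (2.2), we have $\pi_{(S',\mu')}^\vee\cong\pi_{(S',\mu'^{-1})}$ for every non-singular pair. So the operation $\pi\mapsto\pi^\vee\circ\theta$ is induced by
$$(S',\mu')\mapsto(\theta S',\mu'^{-1}\circ\theta).$$
This map fixes $(S,\mu)$, which proves (1).

By §2.3, the packet is formed from the pairs $(S',\mu')$ such that $(S',\epsilon\mu')$ is stably conjugate to $(S,\epsilon\mu)$. The displayed map preserves stable conjugacy. It also commutes with twisting by $\epsilon$, because $\epsilon$ is quadratic and is defined intrinsically by the torus and the numbers $r_\alpha$. Since the map fixes $(S,\mu)$, it preserves the packet. ∎

## 5. Extensions of the parameter

From now on $\varphi={}^Lj_\chi\circ\varphi_\mu$ is a supercuspidal parameter of $H_E$. The objects $S,\mu,\chi,\epsilon,a_\alpha$ are formed over $E$. We may take $\hat S$ to be the pinned torus of $\hat H$.

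Let $\mathcal U$ be the finite set of actions of $\Gamma_F$ on $X^*(S)$ that extend the given action of $\Gamma_E$ and agree with the pinned action of $H$ modulo the Weyl group. Each $u\in\mathcal U$ defines an $F$-form $T_u$ of $S$. The action $\gamma*\alpha=\omega(\gamma)\,u(\gamma)\alpha$ defines a second $F$-form $T_u^{\rm op}$. It agrees with the pinned action of $H^{\rm op}$ modulo the Weyl group.

Let $\mathcal E_u$ be the set of $\tilde\varphi\in\mathcal E$ that normalize $\hat S$ and induce on it the action of $T_u^{\rm op}$.

**Lemma 5.1.** *We have $\mathcal E=\bigsqcup_u\mathcal E_u$. If $\mathcal E_u\ne\emptyset$, then there are no $\gamma\in I_F$ and $\alpha\in R^0$ with $\gamma*\alpha=-\alpha$.*

*Proof.* The groups $P_E=P_F$ and $I_E$ are normal in $W_F$. So every $\tilde\varphi\in\mathcal E$ normalizes $\hat M$, $C$ and $\hat S$. This gives the first claim.

The group $\tilde\varphi(I_F)$ acts on $\hat M$ through a finite cyclic group. It therefore preserves a Borel pair $(B',T')$ of $\hat M$ [St, Theorem 7.5]. The sum of the $B'$-positive coroots is a regular cocharacter fixed by $\tilde\varphi(I_F)$. Its image lies in $C\subset\hat S$, and its centralizer in $\hat M$ is $T'$. Hence $T'=\hat S$, and $I_F$ preserves a positive system in $R^0$ under the action $*$. ∎

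Fix $u$, and write $T=T_u$ and $\gamma\alpha=u(\gamma)\alpha$. Choose any tame $\chi$-data $\chi^{\rm op}$ for $T^{\rm op}$. Let $\zeta$ be the character of $S(E)$ attached by (L1) to the quotient of $\chi$ by the base change of $\chi^{\rm op}$. It is trivial on $S(E)_{0+}$.

**Lemma 5.2.** *The set $\mathcal E_u$ is nonempty if and only if $\mu\zeta$ is trivial on $T(F)$. In that case it is a torsor under $\hat T^{\Gamma_F}$, acting by left multiplication on the values at $w\notin W_E$.*

*Proof.* The elements of $\mathcal E_u$ are the extensions that factor through ${}^Lj_{\chi^{\rm op}}:{}^LT^{\rm op}\to{}^LH^{\rm op}$. By (L1) and (L2), they correspond to the extensions to $W_F$ of a cocycle representing $\varphi_{\mu\zeta}$.

Coboundaries always extend. So an extension exists exactly when $\mu\zeta$ factors through the norm $T^{\rm op}(E)\to T^{\rm op}(F)$. This norm is $t\mapsto t/\bar t$, where the bar is the Galois conjugation of $T(E)$. Its image is open and its kernel is $T(F)$.

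Two extensions differ by a cocycle of $\mathrm{Gal}(E/F)$ in $\hat S^{\Gamma_E}$ for the action $*$. The group of these cocycles is $\hat T^{\Gamma_F}$. ∎

## 6. The comparison of signs

Suppose that $\mu$ is trivial on $T(F)_{0+}$. Then $\mu(\bar t)=\mu(t)^{-1}$ on $T(E)_{0+}$. Applying $\gamma\in\Gamma_F$ to (2.3) gives
$$a_{\gamma*\alpha}=\gamma(a_\alpha),\qquad a_{-\alpha}=-a_\alpha\qquad(\alpha\notin R^0)\tag{6.1}$$
modulo principal units. We can choose representatives for which (6.1) holds exactly. To do so, project one $a_\alpha$ in each orbit onto the appropriate eigenspace of the $2$-group $\mathrm{Gal}(E_\alpha/F_{\pm\alpha})$, and transport it over the orbit.

Suppose also that $T$ is admissibly embedded in $H_\beta$ over $F$. Take $G=\mathrm{Res}_{E/F}H_E$ with $G^\theta=H_\beta$. Since $E/F$ is tame, Weil restriction does not change the groups and representations of §2.2.

The roots of $\mathrm{Res}_{E/F}S$ are the pairs $(\alpha,\pm)$. The Galois action is $\gamma(\alpha,\pm)=(\gamma\alpha,\pm\omega(\gamma))$, and $\theta$ changes the sign. Thus the orbits defining $\nu$ and $e$ are the $\Gamma_E$-orbits of roots $\alpha\in R^0$ that are symmetric over $E$ and have $0\in\mathrm{ord}_E(\alpha)$. For such an orbit,
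$$\begin{aligned}\text{real}&\iff\gamma\alpha=-\alpha\text{ for some }\gamma\in I_F\smallsetminus\Gamma_E,\\ \text{imaginary}&\iff\gamma\alpha=\alpha\text{ for some }\gamma\in I_F\smallsetminus\Gamma_E.\end{aligned}\tag{6.2}$$

**Theorem 6.1.** *For a suitable choice of tame $\chi$-data $\chi^{\rm op}$, we have $\zeta\,\omega_H=\epsilon\,\eta\,\nu$ on $T(F)$.*

*Proof.* We factor all five characters over the $\Gamma_F\times\{\pm1\}$-orbits $O\subset R$, and prove the identity for each orbit. Fix $\alpha\in O$ and $t\in T(F)$. Put
$$L=F_{\pm\alpha},\qquad L_1=F_\alpha,\qquad L_3=EL=E_{\pm\alpha},\qquad M=L_1L_3=E_\alpha.$$
Let $L_2$ be the field of definition of $\alpha$ for the action $*$. Each $L_i/L$ has degree at most two, and the product of their three characters is trivial.

Rescale the valuation so that $\mathrm{val}(L^\times)=\mathbb Z$. If $\alpha\notin R^0$, put $r=r_\alpha$. By (6.1), $a_\alpha$ lies in $L_2$, and it has trace zero over $L$ if $L_2\ne L$. Therefore
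$$r\in\tfrac12+\mathbb Z\ \text{ if }L_2/L\text{ is ramified},\qquad r\in\mathbb Z\ \text{ otherwise}.\tag{6.3}$$

*The factors.* Put $\delta=\alpha(t)$ if $L_1=L$. Otherwise choose $\delta\in L_1^\times$ with $\delta/\tau\delta=\alpha(t)$. Then $\omega_H=\prod_O\omega_O$ on $T(F)$, where
$$\omega_O(t)=\omega_{L_3/L}(N_{L_1/L}\delta).\tag{6.4}$$
This factorization is in [Wa, §5], and we recall the reason. By the projection formula, the contribution of $O$ to the parameter of $\omega_H$ is the corestriction from $W_L$ of $w\mapsto\alpha(\omega(w))$. Corestriction corresponds to restricting characters from $T(L)$ to $T(F)$. Functoriality for the map $\alpha$ from $T_L$ to $\mathbb G_m$, or to the norm-one torus of $L_1/L$, then gives (6.4).

The space $V^\theta$ is the sum of the corresponding root-space quotients for $T\subset H_\beta$. So for $\alpha\notin R^0$,
$$\eta_O(t)=\prod_{\alpha'\in\Gamma_F\backslash O,\ \ r/2\in\mathrm{ord}_F(\alpha')}\mathrm{sgn}_{k_{F_{\alpha'}}^\times}\bar\alpha'(t).\tag{6.5}$$
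Let $\zeta_O,\epsilon_O,\nu_O$ be the products of the factors indexed by roots in $O$. If $\alpha\in R^0$, then $\epsilon_O=\eta_O=1$; statements below that involve $r$ concern $\alpha\notin R^0$. By (6.2), $\nu_O=1$ unless $\alpha\in R^0$ and $L_1,L_3$ are distinct ramified extensions of $L$. That happens only in Case 4(b) below.

**Case 1: $L_3=L$.** Here $L_1=L_2$ and $\omega_O=1$. By (6.1), Kaletha's characters $\chi_\alpha$ on $O$ are equivariant for the action $*$. We take $\chi^{\rm op}=\chi$ on $O$, so that $\zeta_O=1$.

The orbit $O$ splits into two $\Gamma_E\times\{\pm1\}$-orbits, which $\Gamma_F$ interchanges. Since $\Gamma_F$ fixes $t$ and $x$, they contribute the same sign to $\epsilon(t)$. Hence $\epsilon_O=1$.

It remains to show that $\eta_O=1$.

- If $L_1=L$, then $r\in\mathbb Z$. So $r/2\in\mathrm{ord}_F(\alpha)$ if and only if $r/2\in\mathrm{ord}_F(-\alpha)$, and the two factors in (6.5) cancel.
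- If $L_1/L$ is unramified quadratic, then $\bar\alpha(t)$ has norm one, so it is a square in $k_{L_1}$.
- If $L_1/L$ is ramified, then $r/2\notin\frac12\mathbb Z$. The product (6.5) is empty by (2.1).

**Case 2: $L_1=L$ and $L_2=L_3\neq L$.** The root is asymmetric over $F$ and over $E$, and symmetric for $T^{\rm op}$. The set $O$ is a single $\Gamma_E\times\{\pm1\}$-orbit. Since $\alpha(t)\in L^\times$,
$$\zeta_O(t)=\chi_\alpha^{\rm op}(\alpha(t))^{-1}=\omega_{L_3/L}(\alpha(t))=\omega_O(t).$$
We must show that $\epsilon_O=\eta_O$. Write $\mathrm{ord}_F(\alpha)=c+\mathbb Z$. The root $\alpha$ contributes to (6.5) when $r/2\in c+\mathbb Z$. The root $-\alpha$ contributes when $r/2\in c+r+\mathbb Z$.

If $L_3/L$ is unramified, these conditions coincide, so $\eta_O=1$. Also $\epsilon_O=1$, because $\bar\alpha(t)\in k_L^\times$ is a square in $k_{L_3}$.

If $L_3/L$ is ramified, the two cosets are disjoint by (6.3), and their union is $c+\frac12\mathbb Z=\mathrm{ord}_E(\alpha)$. Since $k_{L_3}=k_L$, we get $\eta_O=\epsilon_O$.

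**Case 3: $L_2=L$ and $L_1=L_3\ne L$.** The root is asymmetric over $E$ and for $T^{\rm op}$. Take $\chi_\alpha^{\rm op}=1$, so that $\zeta_O=1$. By (6.4), $\omega_O=1$.

The set $O$ is both a single $\Gamma_F$-orbit and a single $\Gamma_E\times\{\pm1\}$-orbit, and $E_\alpha=F_\alpha$. So $\epsilon_O$ and $\eta_O$ are given by the same formula.

**Case 4: $M/L$ is biquadratic.** Now $O$ is a single symmetric $\Gamma_E$-orbit, and $\delta\in L_1^\times$ may be used in (L1). We have
$$\chi_\alpha^{\rm op}(N_{M/L_2}\delta)=\omega_{L_2/L}(N_{L_1/L}\delta)=\omega_{L_3/L}(N_{L_1/L}\delta)=\omega_O(t).$$
So the required identity is
$$\chi_\alpha(\delta)=\epsilon_O(t)\,\eta_O(t)\,\nu_O(t).\tag{6.6}$$
Since $p$ is odd, exactly one $L_i/L$ is unramified. By (2.1), $\mathrm{ord}_F(\alpha)\subset\mathrm{ord}_E(\alpha)=\frac12\mathbb Z$.

*(a) $L_1/L$ is unramified.* Then $M/L_3$ is unramified, so $\chi_\alpha$ is unramified quadratic. As $M/L_1$ is ramified, $\chi_\alpha(\delta)=1$. By (6.3), $r/2\notin\frac12\mathbb Z$, so $\epsilon_O=\eta_O=1$.

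*(b) $L_2/L$ is unramified.* Then $M/L_3$ and $M/L_1$ are unramified, while $L_1/L$ is ramified. Hence
$$\chi_\alpha(\delta)=(-1)^{2\,\mathrm{val}\,\delta}=\bar\alpha(t)\in\{\pm1\}.$$
If $\alpha\in R^0$, then $O$ is a real orbit, and $\nu_O(t)=\bar\alpha(t)$.

If $\alpha\notin R^0$, then $r/2\in\frac12\mathbb Z=\mathrm{ord}_F(\alpha)=\mathrm{ord}_E(\alpha)$. With $q=|k_L|$ we obtain
$$\epsilon_O(t)\,\eta_O(t)=\bar\alpha(t)^{(q+1)/2}\,\bar\alpha(t)^{(q-1)/2}=\bar\alpha(t).$$

*(c) $L_3/L$ is unramified.* Then $\alpha$ is symmetric ramified over $E$, so $\alpha\notin R^0$. By (6.3), $r/2\notin\frac12\mathbb Z$, so $\eta_O=1$.

The character $\omega_{M/L_3}=\omega_{L_1/L}\circ N_{L_3/L}$ is trivial on $L^\times$. Compute the toral invariant over $E$ with a root vector defined over $L_1$. Then $c_\alpha\in L^\times$, so the invariant is trivial and $\epsilon_O=1$.

It remains to show that $\chi_\alpha$ is trivial on $L_1^\times$. The element $2a_\alpha/\iota$ lies in $L_1$ and has trace zero over $L$. Together with $L^\times$ and $1+\mathfrak p_{L_1}$, it generates $L_1^\times$. The character $\chi_\alpha$ is trivial on these two subgroups, and
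$$\chi_\alpha(2a_\alpha/\iota)=\varepsilon(\tfrac12,\omega_{M/L_3},\psi_{L_3})\;\omega_{M/L_3}(\iota).$$
The Fröhlich–Queyrut theorem [FQ, Theorem 3] says that $\varepsilon(\frac12,\vartheta,\psi_L\circ\mathrm{Tr}_{L_3/L})=\vartheta(\iota)$ for every character $\vartheta$ of $L_3^\times/L^\times$. So this product is $1$.

This proves (6.6) in all cases. ∎

**Corollary 6.2.** *Let $T_u$ be admissibly embedded in $H_\beta$ over $F$, with no prior assumption on $\mu$. The following are equivalent:*

1. *the pair $(\mathrm{Res}_{E/F}S,\epsilon\mu)$ is adapted, and $\epsilon\mu=\omega_H\eta\nu$ on $T_u(F)$;*
2. *$\mathcal E_u\neq\emptyset$.*

*When they hold, $e=1$.*

*Proof.* The characters $\epsilon$ and $\zeta$ have depth zero. So either condition forces $\mu$ to be trivial on $T_u(F)_{0+}$; for (2), use Lemma 5.2 with any tame $\chi^{\rm op}$. Now choose $\chi^{\rm op}$ as in Theorem 6.1. Condition (1) becomes $\mu\zeta=1$ on $T_u(F)$, which is (2) by Lemma 5.2.

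By (6.2), an imaginary orbit would give $\gamma\in I_F$ and $\alpha\in R^0$ with $\gamma*\alpha=-\alpha$. Lemma 5.1 excludes this. ∎

## 7. Proofs of Theorem A and Corollary B

Let $\mathcal U_\varphi=\{u\in\mathcal U\mid\mathcal E_u\neq\emptyset\}$.

**Lemma 7.1.** *For each $u\in\mathcal U_\varphi$ there is an admissible $F$-embedding $j_u:T_u\to H$ that is $H(E)$-conjugate to $j_{\mathfrak w}$.*

*Proof.* By (6.1), the $a_\alpha$ with $\alpha\notin R^0$ can be chosen to be $a$-data for $T_u^{\rm op}$. By Lemma 5.1, no root in $R^0$ is symmetric ramified for $T^{\rm op}_u$. So we can complete these $a$-data by units on $R^0$. Over $E$, this is one of the choices allowed in §2.4.

Since $\gamma(\iota)=\omega(\gamma)\iota$, the elements $a_\alpha/\iota$ are $a$-data for $T_u$ over $F$. The cocycle $m$ of §2.4 is therefore the restriction of the corresponding cocycle of $\Gamma_F$. Trivialize the latter by Kneser's theorem. The resulting embedding is defined over $F$ and represents $j_{\mathfrak w}$ over $E$. ∎

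*Proof of Theorem A.* We show that both sides equal
$$\sum_{u\in\mathcal U_\varphi}\#\{c\in H^1(F,T_u)\mid \mathrm{res}_{E/F}(c)=\lambda_j,\ \ j_u(c)=\beta\}.\tag{7.1}$$

*The left side.* The double cosets in Proposition 3.1 are the $H_\beta(F)$-classes of embeddings $j'$ that are $H(E)$-conjugate to $j$. The image of $j'$ is $\theta$-stable exactly when $j'$ is an $F$-embedding $T_u\to H_\beta$ for some $u\in\mathcal U$, and this $u$ is unique. By Remark 3.2 and Corollary 6.2, such a class contributes $1$ if $u\in\mathcal U_\varphi$, and $0$ otherwise.

Fix $u\in\mathcal U_\varphi$, and represent $\beta$ by a cocycle $b$ that is trivial on $\Gamma_E$. To an admissible $F$-embedding $j'=\mathrm{Ad}(g)\circ j_u:T_u\to H_\beta$, attach the cocycle
$$c_\gamma=j_u^{-1}\big(g^{-1}b_\gamma\,\gamma(g)\big).$$
This is the standard bijection between the $H_\beta(F)$-classes of such embeddings and the fibre of $H^1(F,T_u)\to H^1(F,H)$ over $\beta$.

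By Lemma 7.1, $\mathrm{res}(c)=\mathrm{inv}(j_{\mathfrak w},j')$. So $j'$ is $H(E)$-conjugate to $j$ exactly when $\mathrm{res}(c)=\lambda_j$. This gives (7.1).

*The right side.* By Lemmas 5.1 and 5.2, $\mathcal E$ is the disjoint union of the $\hat T_u^{\Gamma_F}$-torsors $\mathcal E_u$, for $u\in\mathcal U_\varphi$. The group $Z(\hat H)^{\Gamma_F}$ acts on $\mathcal E_u$ through its inclusion in $\hat T_u^{\Gamma_F}$. For $s\in A$ and $w\notin W_E$,
$$s\,\tilde\varphi(w)\,s^{-1}=s\,(w*s)^{-1}\,\tilde\varphi(w)=N(s)\,\tilde\varphi(w),$$
where $N:\hat T_u^{\Gamma_E}\to\hat T_u^{\Gamma_F}$ is the norm.

The group $N(A^\circ)$ contains the identity component of $\hat T_u^{\Gamma_F}$, because $N$ is the squaring map there. So the functions in the theorem are constant on the connected components of $\mathcal E_u$. After choosing an origin in $\mathcal E_u$, they have a basis consisting of the characters $c$ of $\pi_0(\hat T_u^{\Gamma_F})$ with
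$$c\circ N=\lambda_j,\qquad c|_{Z(\hat H)^{\Gamma_F}}=\beta.$$
By Tate–Nakayama and Kottwitz duality, $\pi_0(\hat T_u^{\Gamma_F})^*=H^1(F,T_u)$. Composition with $N$ corresponds to restriction to $E$. Restriction to the centre corresponds to the map to $H^1(F,H)$. This again gives (7.1). ∎

*Proof of Corollary B.* If $\mathrm{res}(c)=\lambda_j$, then $j_u(c)$ becomes trivial over $E$, so it lies in $B$. Summing Theorem A over $\beta\in B$ therefore gives the dimension of the whole $\lambda_j$-eigenspace of $A$ in the functions on $\mathcal E$.

The $S_\varphi$-orbits in $\mathcal E$ correspond to the conjugacy classes of extensions $\tilde\varphi$, and their stabilizers are the groups $S_{\tilde\varphi}$. The $\lambda_j$-eigenspace in the functions on $S_\varphi/S_{\tilde\varphi}$ is $(\mathrm{Ind}_A^{S_\varphi}\lambda_j)^{S_{\tilde\varphi}}$. This proves (2).

For regular $\varphi$ we have $A=S_\varphi$ [K1, Lemma 5.3.4], which gives (1).

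If $\mathcal E=\emptyset$, all the multiplicities in Theorem A vanish. If $\mathcal E\ne\emptyset$, the constant function shows that $\mathrm{Hom}_{H(F)}(\pi_{j_{\mathfrak w}},\omega_H)\neq0$. This proves (3). ∎
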